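\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Orb}{\mathrm{O}}
\newcommand{\TO}{\mathrm{TO}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[A local proof of a fundamental lemma for base change]
{Lattices, resultants, and a local proof of the\\
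parahoric base change fundamental lemma for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, purely local proof of the base change fundamental lemma for
the centers of parahoric Hecke algebras of $\GL_n$, which Feng proved over
local function fields using nearby cycles on moduli of shtukas. By computing a
finite-dimensional trace in two ways, we express elliptic twisted orbital
integrals on $\GL_n$ through integrals of an inverse resultant over $\GL_m$,
$m<n$. The lemma follows by induction on $n$. The argument works in every
characteristic and for every central function, and it includes the vanishing
at elements which are not norms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $E/F$ be an unramified extension of non-archimedean local fields, of degree
$r$ and with Frobenius $\sigma$, and let $G=\GL_n$. The base change fundamental
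lemma is an identity between the integrals
\[
\TO_{\delta\sigma}(\psi)=\int_{G_{\delta\sigma}(F)\backslash G(E)}
\psi(g^{-1}\delta\sigma(g))\,dg,
\qquad
\Orb_\gamma(f)=\int_{G_\gamma(F)\backslash G(F)} f(g^{-1}\gamma g)\,dg ,
\]
where $G_{\delta\sigma}$ is the twisted centralizer of $\delta$ and $G_\gamma$
is the centralizer of $\gamma$. For $\psi$ central in a parahoric Hecke
algebra, it was proved by Haines \cite{Hai09} in characteristic $0$, and by Feng
\cite{Fen20} in characteristic $p$ under a condition on the support of $\psi$.

The statement is local, but the proofs we know for general $n$ and $\psi$ all
rest on a global comparison, either of automorphic trace formulas or of moduli
stacks of shtukas. Our goal is a proof which stays inside linear algebra over
$E$. The only substantial result that we quote is Bernstein's description of
the center (Theorem \ref{thm:center}), part of which is needed to state the
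lemma.

\subsection{The idea of the proof}
We begin with an example. Suppose that $\gamma\in\GL_n(\cO_F)$ has irreducible
characteristic polynomial $P_\gamma$. Every homothety class of lattices in
$F^n$ has exactly one member $L\supset\cO_F^n$ such that $L/\cO_F^n$ can be
generated by $n-1$ elements. So homothety classes correspond to
$\GL_{n-1}(\cO_F)$-orbits of matrices $Y\in(F^n/\cO_F^n)^{n-1}$. By Burnside's
argument, the number of $\gamma$-stable orbits is the average over $h$ of the
number of solutions of $\gamma Y=Yh$. That is,
\begin{equation}\label{eq:toy}
\#\{L:\gamma L=L\}/F^\times=\int_{\GL_{n-1}(\cO_F)}|\Res(P_\gamma,P_h)|^{-1}\,dh .
\end{equation}
The left side is an orbital integral on $\GL_n$. The right side is the integral
of a class function on $\GL_{n-1}$, so it is determined by orbital integrals on
that smaller group.

We prove a version of \eqref{eq:toy} which allows a twist by $\sigma$, a
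parahoric level, and an arbitrary element $z$ of the center. For $m<n$, the
operator $(\delta\sigma)^{-1}z$ acts on functions on $n\times m$ matrices, and we
take its trace on a large finite-dimensional truncation. Computed directly, the
trace is the integral of a central function on $\GL_m(E)$ against an inverse
resultant. Computed from a resolution by lattice chains, it is a combination of
twisted orbital integrals on $\GL_n(E)$, with coefficients independent of $E$.
These relations form a triangular system, so for elliptic elements the
fundamental lemma in ranks less than $n$ implies it in rank $n$. The other
elements are handled by the usual descent to a Levi subgroup.

\subsection{Statement of the base change fundamental lemma}\label{ssec:statement}

\subsubsection{Parahoric Hecke algebras}
Let $J$ be a standard parahoric subgroup, over $E$ or over $F$: the preimage in
$K=\GL_n(\cO_E)$, resp.\ $\GL_n(\cO_F)$, of the block upper triangular group
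with given block sizes. Let $\cH_{G(E),J}$ and $\cH_{G(F),J}$ be the algebras of
compactly supported $J$-biinvariant functions. We use complex coefficients; for
$\overline{\mathbf{Q}}_\ell$-coefficients, fix an isomorphism
$\overline{\mathbf{Q}}_\ell\cong\CC$.

\subsubsection{The base change homomorphism}
Convolution with the indicator function $\mathbb{I}_K$, followed by the Satake
transform, identifies the center of each algebra with
\[
\cZ_n:=\CC[\xi_1^{\pm1},\dots,\xi_n^{\pm1}]^{S_n}.
\]
In these terms $b\colon Z(\cH_{G(E),J})\to Z(\cH_{G(F),J})$ is given by
$(bz)(\xi_1,\dots,\xi_n)=z(\xi_1^r,\dots,\xi_n^r)$.

\subsubsection{The norm map}
For $\delta\in G(E)$ put $N\delta=\delta\sigma(\delta)\cdots\sigma^{r-1}(\delta)$.
An element $\gamma\in G(F)$ is a \emph{norm of $\delta$} if it is conjugate to
$N\delta$ in $G(E)$. If the characteristic polynomial $P$ of $\gamma$ is
separable, then $G_{\delta\sigma}(F)$ and $G_\gamma(F)$ are both canonically
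isomorphic to $(F[X]/P)^\times$ (Lemma \ref{lem:norm}).

\subsubsection{Normalization of Haar measures}
We use the same Haar measure on these two tori. On each of $G(E)$ and $G(F)$,
one Haar measure is used both for convolution and for orbital integrals. This
amounts to viewing elements of Hecke algebras as measures, so the statement
below does not depend on the choice. We take $\vol(J)=1$.

\subsection{Statement of results}

\begin{thm}\label{main}
Let $E/F$ be an unramified extension of non-archimedean local fields of any
characteristic. Let $\psi\in Z(\cH_{\GL_n(E),J})$, and let $\gamma\in\GL_n(F)$
have separable characteristic polynomial. If $\gamma$ is a norm of
$\delta\in\GL_n(E)$, then
\[
\TO_{\delta\sigma}(\psi)=\Orb_\gamma(b(\psi)).
\]
If $\gamma$ is not a norm, then $\Orb_\gamma(b(\psi))=0$.
\end{thm}

The main theorem of \cite{Fen20} is the first assertion, for $F$ of
characteristic $p$ and $\psi$ in the span of the basis elements $\psi_\mu$ with
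$|\mu|=0$.

\subsubsection{Related work}
What is new here is the proof. In characteristic $0$, the spherical case is due
to Arthur--Clozel \cite{AC89} for $\GL_n$ and to Clozel \cite{Clo90} and Labesse
\cite{Lab90} in general, and the parahoric case to Haines \cite{Hai09}. In
characteristic $p$, Feng's work builds on that of Ng\^o \cite{Ngo06}; see also
\cite{Lau04,HL11}. Bartling and Ito \cite{BI26} recently deduced the
characteristic $p$ identity from Haines's theorem, by constructing affine
Springer fibers over families of close local fields. Jiang \cite{Jia26} proved
the Iwahori and depth-zero cases, including the vanishing statement, by
stabilizing trace formulas over function fields. These last two papers treat all
unramified groups, while our method is special to $\GL_n$. Local proofs were
known for unit elements \cite{Kot86} and, by explicit calculation, in small rank
\cite{Lan80,Kot80,RD10}.

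Several ingredients of our proof have precedents. The descent and integration
formulas of \S\ref{sec:background} are standard \cite{AC89,Hai09}; we prove them
in order to cover all characteristics. The complex of \S\ref{sec:resolution} is
modeled on the coefficient systems of Schneider--Stuhler \cite{SS97} and on their
truncations in Meyer--Solleveld \cite{MS10}. For $m=0$, $r=1$ and $z=1$ our trace
identity is the one behind Kottwitz's Euler--Poincar\'e function \cite{Kot88}.
Lemma \ref{lem:flat} is a known property of the type II theta correspondence
\cite{Min08,MT23}. The use of resultants was suggested by the theory of $p$-adic
random matrices, where cokernels of polynomials in a matrix are studied by
counting modules; see \cite{SVP26}. Finally, Beuzart-Plessis \cite{BP21} proved
the Jacquet--Rallis fundamental lemma by a local induction on the rank, using a
Weil representation in a different way.

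\subsection{Summary of the paper}
In \S\ref{sec:background} we recall the Bernstein center and the basic
properties of twisted orbital integrals. In \S\ref{sec:resolution} we resolve
the space of functions on $n\times m$ matrices. In \S\ref{sec:trace} we compute
the trace in two ways and deduce Theorem \ref{main}.

\section{Notation}

Everything is set up over $E$. Taking $r=1$ gives the corresponding objects and
statements over $F$.

\begin{itemize}
\item $\varpi$ is a uniformizer of $F$, $v$ is the valuation with $v(\varpi)=1$,
and $|\cdot|$ is the normalized absolute value of $F$. We write $\cO=\cO_E$,
$k=\cO/\varpi$ and $q=q_E=\#k$.
\item $G_n=\GL_n(E)$ and $V=E^n$. The \emph{degree} of an $\cO$-lattice in $V$
is $\deg(g\cO^n)=-v(\det g)$. It increases with the lattice.
\item A \emph{composition} of $n$ is a sequence $\nu=(\nu_1,\dots,\nu_l)$ of
integers $\nu_i\geq0$ with sum $|\nu|=n$. We write $\mu\leq\lambda$ if $\mu$ and
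$\lambda$ have the same length and $\mu_i\leq\lambda_i$ for all $i$.
\item $\Fl_\nu$ is the set of chains of lattices
$\varpi M_l=M_0\subset M_1\subset\dots\subset M_l$ in $V$ with
$\dim_kM_i/M_{i-1}=\nu_i$. The standard chain $x_\nu$ is fixed by $\sigma$, its
stabilizer is the standard parahoric $J_\nu$, and $\Fl_\nu=G_n/J_\nu$.
Inserting a zero part in $\nu$ only repeats a lattice, and we identify the two
sets of chains.
\item For $\delta\in G_n$, we write $\Phi=\delta\sigma$ for the semilinear
automorphism of $V$, and $P_\delta$ for the characteristic polynomial of
$\Phi^r=N\delta$. It lies in $F[X]$, since
$\sigma(N\delta)=\delta^{-1}(N\delta)\delta$.
\item Polynomials denoted $P,P',\dots$ are monic, in $F[X]$, and have nonzero
constant term. If $P$ and $P'$ have roots $\alpha_i$ and $\beta_j$, we put
\[
R(P,P')=\Big|\prod_{i,j}(1-\alpha_i/\beta_j)\Big| .
\]
\end{itemize}

\section{Central functions and twisted orbital integrals}\label{sec:background}

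\subsection{The Bernstein center}
For a Levi subgroup $M=G_{n_1}\times\dots\times G_{n_j}$ of $G_n$, let
$\Rep^I(M)$ be the category of smooth representations generated by their
Iwahori-fixed vectors. The following facts hold in any characteristic; see
\cite{Bor76}, \cite{Ber84}, \cite[\S2]{BDK86} and \cite[\S3]{Hai09}.

\begin{thm}[Borel, Bernstein]\label{thm:center}\leavevmode
\begin{enumerate}
\item The ring of endomorphisms of the identity functor of $\Rep^I(M)$ is
$\cZ_{n_1}\otimes\dots\otimes\cZ_{n_j}$. An element $z$ acts on the normalized
principal series of unramified characters $\chi_1,\dots,\chi_n$ by
$z(\chi_1(\varpi),\dots,\chi_n(\varpi))$.
\item Normalized parabolic induction and normalized Jacquet functors between $M$
and $G_n$ preserve these categories, and commute with every
$z\in\cZ_n\subset\cZ_{n_1}\otimes\dots\otimes\cZ_{n_j}$.
\item Each $z\in\cZ_n$ acts on $J_\nu$-fixed vectors through a unique
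$z_\nu\in\cH_{G_n,J_\nu}$, and $z\mapsto z_\nu$ is an isomorphism onto the
center. Its inverse is the identification of \S\ref{ssec:statement}.
\end{enumerate}
\end{thm}

By (1), $z$ acts on a twist $\pi\otimes c^{v\circ\det}$ as
$z(c\xi_1,\dots,c\xi_n)$ acts on $\pi$. In particular, if $z$ is homogeneous of
degree $d$, then $z_\nu$ is supported where $v\circ\det=d$.

The permutation representation $\CC[\Fl_\nu]$ lies in $\Rep^I(G_n)$. We write
the action of $z$ on it as $z[x]=\sum_yz(x,y)[y]$, so that
$z(gx_\nu,hx_\nu)=z_\nu(g^{-1}h)$.

\subsection{Twisted conjugacy}

\begin{lemma}\label{lem:norm}
Let $\gamma\in\GL_n(F)$ have separable characteristic polynomial $P$. Put
$A=F[\gamma]\cong F[X]/P$, $A_E=A\otimes_FE$ and $T=A^\times$.
\begin{enumerate}
\item The set $\{\delta\in G_n:P_\delta=P\}$ is nonempty if and only if
$\gamma\in N(A_E^\times)$. It is then a single $\sigma$-conjugacy class, with
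twisted centralizer $F[N\delta]^\times\cong T$.
\item If $P$ is irreducible and $r$ divides $v(P(0))$, then this set is nonempty.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $P_\delta=P$, then after $\sigma$-conjugation $N\delta=\gamma$. Both
$\Phi$ and $\sigma$ commute with $\gamma=\Phi^r$, so $\delta\in A_E^\times$. By
Hilbert's Theorem 90, elements of $A_E^\times$ with the same norm are
$\sigma$-conjugate. An element of $G_n$ commuting with $\Phi$ commutes with
$\gamma$, hence lies in $A_E^\times$, hence commutes with $\delta$ and $\sigma$.
So the twisted centralizer is $T$.

(2) Let $f$ be the residue degree of the field $A$. Then $A_E$ is a product of
unramified extensions of $A$ of degree $r/\gcd(r,f)$. This degree divides the
valuation $v_A(\gamma)$, because $fv_A(\gamma)=v(P(0))$. So $\gamma$ is a norm.
\end{proof}

For separable $P$, we define $\Orb^E_P(f)=\TO_{\delta\sigma}(f)$ if $P=P_\delta$,
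and $\Orb_P^E(f)=0$ if there is no such $\delta$. The integral converges, since
the $\sigma$-conjugacy class is closed by (1). Theorem \ref{main} now reads
\begin{equation}\label{eq:FL}
\Orb^E_P(z_\nu)=\Orb^F_P((bz)_\nu)\qquad\text{for all $z$, $\nu$ and separable $P$.}
\end{equation}
If $P=P_\delta$ and $T$ is the twisted centralizer, with stabilizers $T_x$, then
\begin{equation}\label{eq:sum}
\Orb^E_P(z_\nu)=\sum_{x\in T\backslash\Fl_\nu}\frac{z(x,\Phi x)}{\vol(T_x)} .
\end{equation}

Every Jacobian in this paper comes from the next lemma.

\begin{lemma}\label{lem:det}
If $\theta$ is a $\sigma$-semilinear endomorphism of a finite-dimensional
$E$-vector space $W$, then $\det_F(1-\theta)=\det_E(1-\theta^r)$. In particular,
for $\delta\in G_n$, $h\in G_m$ and $\theta(Y)=\delta\sigma(Y)h^{-1}$ on
$\Mat_{n\times m}(E)$, we have $|\det_F(1-\theta)|=R(P_\delta,P_h)$.
\end{lemma}

\begin{proof}
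The first assertion holds because $\theta$ cyclically permutes the $r$ summands
of $W\otimes_FE$. For the second, note that $\theta^r(Y)=(N\delta)Y(Nh)^{-1}$.
\end{proof}

\subsection{Descent}

\begin{lemma}\label{lem:descent}
Let $P=P'P''$ be separable, with factors of degrees $n',n''>0$. Write
$z\in\cZ_n$ as $\sum_iz_i'\otimes z_i''\in\cZ_{n'}\otimes\cZ_{n''}$, and put
$\Delta=|P'(0)|^{n''}|P''(0)|^{-n'}$. Then, for the product measure on the torus,
\[
\Orb^E_P(z_\nu)=\frac{\Delta^{1/2}}{R(P',P'')}
\sum_{\nu'+\nu''=\nu}\sum_i\Orb^E_{P'}(z'_{i,\nu'})\,\Orb^E_{P''}(z''_{i,\nu''}),
\]
where $\nu'$ and $\nu''$ are compositions of $n'$ and $n''$.
\end{lemma}

\begin{proof}
If $P=P_\delta$, then $V$ is the direct sum of the $\Phi$-stable subspaces
$V'=\ker P'(\Phi^r)$ and $V''=\ker P''(\Phi^r)$. So $P$ has the form $P_\delta$
exactly when both $P'$ and $P''$ do, and we may assume that
$\delta=(\delta',\delta'')$ lies in $M=G_{n'}\times G_{n''}$. Let
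$U\cong\Mat_{n'\times n''}(E)$ be the unipotent radical of the stabilizer of
$V'$, and let $\eta$ be the modulus of the action of $M$ on $U$. The map
$\theta(u)=\Phi u\Phi^{-1}$ multiplies volumes in $U$ by $\eta(\delta)=\Delta$.

By the Bruhat--Iwasawa decomposition, each $U$-orbit in $\Fl_\nu$ contains a
chain which splits along $V'\oplus V''$. This chain is unique, since $U$
preserves intersections with $V'$ and projections to $V''$. The split chains
form the set $\Fl^M=\coprod\Fl_{\nu'}\times\Fl_{\nu''}$. For $x\in\Fl^M$, Lemma
\ref{lem:det} and the equality $U_{\Phi x}=\theta(U_x)$ give
\[
\sum_{y\in Ux}z(y,\Phi y)
=\frac1{\vol(U_x)}\int_Uz\big(x,u^{-1}\theta(u)\Phi x\big)\,du
=\frac{\Delta}{R(P',P'')}\sum_{y\in U\Phi x}z(x,y).
\]
The last sum is a matrix entry of $z$ on the normalized Jacquet module
$\CC[\Fl^M]\otimes\eta^{-1/2}$ of $\CC[\Fl_\nu]$. We have $\Phi x=gx$ for some
$g\in M$ with $\eta(g)=\Delta$. So by Theorem \ref{thm:center}(2), that sum
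equals $\Delta^{-1/2}\sum_iz_i'(x',\Phi x')z_i''(x'',\Phi x'')$, where
$x=(x',x'')$. Now divide by $\vol(T_x)$, sum over $T\backslash\Fl^M$, and use
\eqref{eq:sum}.
\end{proof}

\subsection{Integration of class functions}

\begin{lemma}\label{lem:weyl}
Let $f\in C_c^\infty(\GL_m(E))$ and $f'\in C_c^\infty(\GL_m(F))$ satisfy
$\Orb_P^E(f)=\Orb_P^F(f')$ for all separable $P$. Then for every continuous
function $\kappa$ of $P$,
\[
\int_{\GL_m(E)}f(h)\kappa(P_h)\,dh=\int_{\GL_m(F)}f'(h)\kappa(P_h)\,dh .
\]
On the right, $P_h$ is the characteristic polynomial of $h$ itself.
\end{lemma}

\begin{proof}
We compare the pushforwards of $f\,dh$ and $f'\,dh$ under $h\mapsto P_h$. The
$h$ with $P_h$ inseparable form the zero set of a nonzero polynomial over $F$,
which has measure zero. So we may work near a separable polynomial. Let $A$ and
$T$ be attached to it as in Lemma \ref{lem:norm}. The characteristic polynomial
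identifies a small open set $\Omega\subset T$ with a neighborhood of the given
polynomial. It suffices to show that on $\Omega$ the pushforward of $f\,dh$ is
\begin{equation}\label{eq:weyl}
\big|\det(1-\Ad\gamma\mid\Mat_m(F)/A)\big|\cdot\Orb^E_{\det(X-\gamma)}(f)\,d\gamma ,
\end{equation}
since the case $r=1$ then gives the same measure for $f'$.

The map $N\colon A_E^\times\to T$ is a submersion, as its differential is the
trace. Shrinking $\Omega$, we may assume either that $\Omega$ misses the open
subgroup $N(A_E^\times)$, in which case both measures vanish, or that $N$ has an
analytic section $s$ over $\Omega$. In the second case, Lemma \ref{lem:norm}
shows that $(g,\gamma)\mapsto g^{-1}s(\gamma)\sigma(g)$ is a bijection from
$(T\backslash G_m)\times\Omega$ onto the preimage of $\Omega$ in $G_m$. By
equivariance it is enough to find its Jacobian at $g=1$, where the differential
is
\[
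\Mat_m(E)/A\,\oplus A\to\Mat_m(E),\qquad
(Y,Z)\mapsto(\Ad(s(\gamma))\sigma-1)Y+ds(Z).
\]
The restriction $A_E/A\oplus A\to A_E$ preserves volume, because $ds$ is a
section of the trace and the sequence
$0\to\cO_F\to\cO\xrightarrow{\sigma-1}\cO\xrightarrow{\Tr}\cO_F\to0$ is exact.
On the quotient $\Mat_m(E)/A_E$, Lemma \ref{lem:det} gives the determinant in
\eqref{eq:weyl}.
\end{proof}

\section{A resolution of the space of functions on matrices}\label{sec:resolution}

\subsection{Setup}
Fix an integer $0\leq m<n$ and a composition
$\lambda=(\lambda_1,\dots,\lambda_l)$ of $m$. We identify $V^m$ with
$\Mat_{n\times m}(E)$. Let $\cS$ be the space of locally constant, compactly
supported functions on $V^m$ which are invariant under right multiplication by
$J_\lambda\subset G_m$. (For $m=0$, the group $G_0$ is trivial and
$\cS=\cZ_0=\CC$.) The group $G_n\rtimes\langle\sigma\rangle$ acts on $\cS$ by
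$(g\phi)(Y)=\phi(g^{-1}Y)$. For lattices $L'\subset L$, let
$\cS(L/L')\subset\cS$ be the finite-dimensional space of functions supported on
$L^m$ and invariant under translation by $(L')^m$.

\begin{defn}
A \emph{$p$-simplex} is a sequence of lattices
$s=(L_0\supsetneq\dots\supsetneq L_p)$ with $L_p\supset\varpi L_0$, equality
being allowed here. Put
\[
\cS_s=\cS(L_p/\varpi L_0),\qquad C_p=\bigoplus_{p\text{-simplices }s}\cS_s .
\]
Omitting a vertex can only enlarge $\cS_s$. The alternating sum of these
inclusions makes $C_\bullet$ a complex, and summation gives an augmentation
$\epsilon\colon C_0\to\cS$. All these maps commute with
$G_n\rtimes\langle\sigma\rangle$.
\end{defn}

\subsection{Two bases}\label{ssec:bases}
Let $W=L_p/\varpi L_0$. For $Y\in W^m$, let $W_i$ be the span of the first
$\lambda_1+\dots+\lambda_i$ columns of $Y$. By column reduction, this identifies
the $J_\lambda$-orbits on $W^m$ with the flags
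$0=W_0\subset\dots\subset W_l\subset W$ such that
$\dim W_i/W_{i-1}\leq\lambda_i$. The indicator functions of orbits therefore
form a basis of $C_p$, indexed by the chains
\begin{equation}\label{eq:basis1}
\varpi L_0=M_0\subset\dots\subset M_l\subset L_p\subsetneq\dots\subsetneq L_0,
\qquad\dim M_i/M_{i-1}\leq\lambda_i .
\end{equation}

The sums over $J_\lambda$-orbits of characters of $W^m$ form a second basis. A
character of $W^m$ is an $m$-tuple in the $k$-vector space
$\mathrm{Hom}(W,\CC^\times)$, and $J_\lambda$ acts on such tuples through the
transpose. So the same classification applies, with the order of the blocks
reversed. After taking annihilators, the second basis of $C_p$ is indexed by the
chains
\begin{equation}\label{eq:basis2}
\varpi L_p\subsetneq\dots\subsetneq\varpi L_0\subset M'_0\subset\dots\subset M'_l=L_p,
\qquad\dim M'_i/M'_{i-1}\leq\lambda_i .
\end{equation}

Neither basis involves a choice, so $G_n\rtimes\langle\sigma\rangle$ permutes
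each of them through its action on chains. Thus each basis identifies $C_p$ with
a finite direct sum of representations $\CC[\Fl_\nu]$.

\subsection{Truncation}
For an integer $e\geq0$, put $L^-=\varpi^e\cO^n$ and $L^+=\varpi^{-e}\cO^n$. Let
$\cS^e=\cS(L^+/\varpi L^-)$, and let $C^e_\bullet\subset C_\bullet$ be the
finite-dimensional subcomplex given by the simplices with $L_0\subset L^+$ and
$L_p\supset L^-$.

\begin{lemma}\label{lem:exact}
The augmentation $\epsilon\colon C_\bullet^e\to\cS^e$ is a resolution.
\end{lemma}

\begin{proof}
Filter $C^e_\bullet$ by $\deg L_0$. In the first basis, the associated graded
complex is a direct sum over pairs consisting of a lattice
$L^-\subset L_0\subset L^+$ and an orbit $YJ_\lambda$ in $(L_0/\varpi L_0)^m$.
Lift $Y$ to $L_0^m$, and write $\langle Y\rangle$ for the $\cO$-span of its
columns. Up to shift and sign, the summand of this pair is the augmented chain
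complex of the poset
\[
\{L:\ \langle Y\rangle+L^-+\varpi L_0\subset L\subsetneq L_0\}.
\]
If the poset is nonempty, it has a least element and the summand is acyclic. By
Nakayama's lemma it is empty exactly when $L_0=\langle Y\rangle+L^-$, and then
the summand is $\CC$ in degree $0$.

So the homology of $C_\bullet^e$ lies in degree $0$, with a basis indexed by the
pairs of the second kind. The map $\epsilon$ sends such a basis vector to the
indicator function of
\[
YJ_\lambda+(\varpi L_0)^m=YJ_\lambda+(\varpi L^-)^m ;
\]
the equality holds because $J_\lambda\supset1+\varpi\Mat_m(\cO)$ and
$Y\cdot\varpi\Mat_m(\cO)=(\varpi\langle Y\rangle)^m$. Each $J_\lambda$-orbit on
$(L^+/\varpi L^-)^m$ arises exactly once in this way, since it determines
$L_0=\langle Y\rangle+L^-$.
\end{proof}

Let $\Pi\colon\cS\to\cS^e$ be the projection which averages over translations by
$(\varpi L^-)^m$ and then multiplies by the indicator function of $(L^+)^m$. To
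lift it to the complex, put
\[
\rho(L)=(L+L^-)\cap L^+ .
\]
This map preserves inclusions, and $\varpi L\subset L'$ implies
$\varpi\rho(L)\subset\rho(L')$. If $\phi\in\cS_s$, then $\Pi\phi$ is supported on
$\rho(L_p)^m$ and invariant under $(\varpi\rho(L_0))^m$. We thus obtain a chain
map $\Pi\colon C_\bullet\to C^e_\bullet$, compatible with $\epsilon$, by sending
$\phi\in\cS_s$ to $\Pi\phi\in\cS_{\rho(s)}$ when the $\rho(L_i)$ are distinct,
and to $0$ otherwise. It is the identity on $C^e_\bullet$.

\subsection{The action of the center}
Since $\cS=\bigcup_e\cS^e$, Lemma \ref{lem:exact} shows that $\cS$ is a quotient
of $C_0$. So $\cS$ lies in $\Rep^I(G_n)$, and $\cZ_n$ acts on the augmented
complex $C_\bullet\to\cS$. For $z\in\cZ_n$, define $z^\flat\in\cZ_m$ by
\begin{equation}\label{eq:flat}
z^\flat(\xi_1,\dots,\xi_m)=z\big(q^{\frac{n-m}2}\xi_1,\dots,q^{\frac{n-m}2}\xi_m,\,
q^{\frac{1-n}2},q^{\frac{3-n}2},\dots,q^{\frac{n-2m-1}2}\big).
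\end{equation}

\begin{lemma}\label{lem:flat}
For $\phi\in\cS$ we have
$(z\phi)(Y)=\int_{G_m}z^\flat_\lambda(h)\,\phi(Yh^{-1})\,dh$.
\end{lemma}

\begin{proof}
First consider the functions $\phi$ supported on matrices of rank $m$. Sending
$\phi$ to $g\mapsto\big(h\mapsto\phi(g^{-1}\binom h0)\big)$ embeds them in the
unnormalized induction of $\CC[G_m/J_\lambda]\boxtimes1$ from the upper
triangular parabolic with Levi $G_m\times G_{n-m}$. This is the normalized
induction of
\[
\big(\CC[G_m/J_\lambda]\otimes q^{\frac{n-m}2\,v\circ\det}\big)\boxtimes
q^{-\frac m2\,v\circ\det}.
\]
The second factor is a constituent of the principal series whose parameters are
the last $n-m$ arguments in \eqref{eq:flat}. By Theorem \ref{thm:center}, $z$
therefore acts through the action of $z^\flat$ on $\CC[G_m/J_\lambda]$, which is
right convolution by $z^\flat_\lambda$. This is the stated formula.

In general, both sides commute with $G_n$, so we may assume that $\phi$ is fixed
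by the Iwahori subgroup. Then $z$ acts on $\phi$ through a compactly supported
function. At a matrix $Y$ of rank $m$, both sides thus depend only on the values
of $\phi$ on a compact open set of matrices of rank $m$, which we may take stable
under the Iwahori subgroup and $J_\lambda$. So they agree at $Y$ by the first
case. Such $Y$ are dense, and both sides are locally constant.
\end{proof}

\section{Calculation of the trace}\label{sec:trace}

\subsection{Setup}\label{ssec:setup}
We keep the notation of \S\ref{sec:resolution}. Fix $\delta\in G_n$ with
$P_\delta$ irreducible, and $z\in\cZ_n$ homogeneous of degree $v(\det\delta)$.
The operator
\[
\Theta=\Phi^{-1}z
\]
acts on the augmented complex $C_\bullet\to\cS$. We will compute
$\Tr(\Pi\Theta,\cS^e)$ for large $e$ in two ways.

\begin{lemma}\label{lem:finite}
For each integer $a$, there are only finitely many lattices $L$ modulo
$\varpi^\Z$ with $\varpi^a\Phi^{-1}L\subset L$.
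\end{lemma}

\begin{proof}
The characteristic polynomial of $\Phi^r$ on a $\Phi$-stable subspace of $V$
lies in $F[X]$ and divides $P_\delta$, so the subspace is $0$ or $V$. Put
$\Psi=\varpi^a\Phi^{-1}$. It follows that $w,\Psi w,\dots,\Psi^{n-1}w$ is a basis
of $V$ for each $w\neq0$. The lattice spanned by this basis is locally constant
in $w$. By compactness, it contains a fixed $\varpi^c\cO^n$ for all
$w\in\cO^n\setminus\varpi\cO^n$. If $\Psi L\subset L$, scale $L$ so that it lies
in $\cO^n$ but not in $\varpi\cO^n$. Then $\varpi^c\cO^n\subset L\subset\cO^n$.
\end{proof}

On $\CC[\Fl_\nu]$, the coefficient of $[x']$ in $\Theta[x]$ is $z(x,\Phi x')$.
The functions $z_\nu$ are finite in number, and each has compact support on
which $v\circ\det=v(\det\delta)$. So there is an integer $a$ such that, whenever
$z(x,\Phi x')\neq0$, corresponding lattices $L$ of $x$ and $L'$ of $x'$ satisfy
\begin{equation}\label{eq:near}
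\deg L'=\deg L,\qquad\varpi^aL\subset\Phi L'\subset\varpi^{-a}L .
\end{equation}
We enlarge $a$ so that also $\varpi^a\Phi^{-1}\cO^n\subset\cO^n$. Let $\cF$ be the
set of lattices $L'$ which satisfy \eqref{eq:near} for some $L$ with
$\varpi^a\Phi^{-1}L\subset L$. By Lemma \ref{lem:finite}, $\cF/\varpi^\Z$ is
finite. Hence, for large $e$,
\begin{equation}\label{eq:large}
\text{every $L'\in\cF$ satisfies $L'\subset L^+$ or $\varpi L'\supset L^-$.}
\end{equation}

Write $t(x)=z(x,\Phi x)$ for the diagonal entries of $\Theta$. If $t(x)\neq0$,
then all the lattices of $x$ lie in $\cF$. So we may define the finite sum
\[
I(\nu)=\sum_{x\in\Fl_\nu/\varpi^\Z}t(x).
\]
If $P_\delta$ is separable, then \eqref{eq:sum} gives
\begin{equation}\label{eq:I}
I(\nu)=\vol(T/\varpi^\Z)\cdot\TO_{\delta\sigma}(z_\nu).
\end{equation}

\subsection{Calculating the trace on functions}
Since $P_\delta$ is irreducible of degree $n>m$, we have $R(P_\delta,P')\neq0$
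for every $P'$ of degree $m$.

\begin{prop}\label{prop:A}
For large $e$,
\[
\Tr(\Pi\Theta,\cS^e)=\int_{G_m}\frac{z^\flat_\lambda(h)}{R(P_\delta,P_h)}\,dh .
\]
\end{prop}

\begin{proof}
Put $\theta_h(Y)=\delta\sigma(Y)h^{-1}$, $B^+=(L^+)^m$ and $B^-=(\varpi L^-)^m$.
By Lemma \ref{lem:flat},
$\Theta\phi=\int z^\flat_\lambda(h)\,(\phi\circ\theta_h)\,dh$. This formula
defines an element of $\cS$ even if $\phi$ is not $J_\lambda$-invariant, so we
may compute the trace on the space of all functions on $B^+/B^-$. In the basis
of indicator functions of cosets, the map $\phi\mapsto\Pi(\phi\circ\theta_h)$
has trace
\[
\vol\{Y\in B^+:(1-\theta_h)Y\in B^-\}\big/\vol(B^-).
\]
By Lemma \ref{lem:det}, $1-\theta_h$ is invertible. For large $e$ we have
$(1-\theta_h)^{-1}B^-\subset B^+$ for all $h$ in the compact support of
$z^\flat_\lambda$. The ratio is then
$|\det_F(1-\theta_h)|^{-1}=R(P_\delta,P_h)^{-1}$.
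\end{proof}

\subsection{Calculating the trace on the complex}
For a $p$-simplex $s$, let $t(s)$ be the trace of the block $\cS_s\to\cS_s$ of
$\Theta$ on $C_p$. It is the sum of $t(x)$ over the chains \eqref{eq:basis1}
belonging to $s$, and also over the chains \eqref{eq:basis2} belonging to $s$.
In sums over $s=(L_0,\dots,L_p)$ below, the dimension $p$ varies.

\begin{lemma}\label{lem:cancel}
For every lattice $L$,
\[
\sum_{s:\,L_0=L}(-1)^pt(s)=0\qquad\text{and}\qquad\sum_{s:\,L_p=L}(-1)^pt(s)=0 .
\]
\end{lemma}

\begin{proof}
For the first sum, use the chains \eqref{eq:basis1}. If $M_l\neq L_p$, append
$M_l$ to $s$ as a new last vertex. If $M_l=L_p$, remove the last vertex; here
$p>0$, because $\dim M_l/\varpi L_0\leq m<n$. This is an involution which fixes
$L_0$ and changes the parity of $p$. It changes the chain $x$ only by a
repetition, so it preserves $t(x)$.

For the second sum, use the chains \eqref{eq:basis2}, and insert or remove
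$\varpi^{-1}M_0'$ as the first vertex. Removal is possible because
$\dim L_p/M_0'\leq m<n$.
\end{proof}

\begin{prop}\label{prop:B}
For large $e$,
\[
\Tr(\Pi\Theta,\cS^e)=\frac1n\sum_{\mu\leq\lambda}\ \sum_c(-1)^{j-1}c_1\,I(\mu,c),
\]
where $c=(c_1,\dots,c_j)$ runs over the compositions of $n-|\mu|$ with positive
parts, and $(\mu,c)$ is the concatenation.
\end{prop}

\begin{proof}
By Lemma \ref{lem:exact}, the trace equals $\sum_p(-1)^p\Tr(\Pi\Theta,C^e_p)$.

\emph{Step 1: the projection contributes no extra terms.}
The diagonal block of $\Pi\Theta$ at a simplex $s$ of $C^e_\bullet$ is the sum of
the maps $\cS_s\xrightarrow{\Theta}\cS_{s'}\xrightarrow{\Pi}\cS_s$ over the $s'$
of the same dimension with $\rho(s')=s$. Suppose that such a map is nonzero. Let
$L'$ be a vertex of $s'$ and $L=\rho(L')$ the corresponding vertex of $s$. They
satisfy \eqref{eq:near}, and $L^+$ is stable under $\varpi^a\Phi^{-1}$, so
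\[
\varpi^a\Phi^{-1}L\subset L'\cap L^+\subset\rho(L')=L .
\]
Thus $L'\in\cF$. By \eqref{eq:large}, $L=\rho(L')$ either contains $L'$ or is
contained in it. The two lattices have the same degree, so $L'=L$. Hence $s'=s$.
Writing $[\,\cdot\,]$ for the indicator of a condition, we obtain
\[
\Tr(\Pi\Theta,\cS^e)=\sum_s(-1)^pt(s)\,[L_0\subset L^+]\,[L_p\supset L^-].
\]

\emph{Step 2: replacing the cutoffs by conditions on the degree.}
If $t(s)\neq0$, then the vertices of $s$ lie in $\cF$. By \eqref{eq:large}
applied to $L_0$, at least one of the two conditions holds. So their product can
be replaced by
\[
[L_0\subset L^+]+[L_p\supset L^-]-1 .
\]
Fix $i\in\Z$. The functions $[L\subset L^+]-[\deg L\leq i]$ and
$[L\supset L^-]-[\deg L>i]$ vanish at all but finitely many $L$ in each
$\varpi^\Z$-orbit, hence at all but finitely many $L\in\cF$. By Lemma
\ref{lem:cancel}, we may therefore replace the weight again, by
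\[
[\deg L_0\leq i]+[\deg L_p>i]-1=-[\deg L_p\leq i<\deg L_0].
\]
Now sum over $i=1,\dots,n$. Since $t(\varpi s)=t(s)$ and
$\deg\varpi L=\deg L-n$, we get
\[
n\Tr(\Pi\Theta,\cS^e)=\sum_{s\bmod\varpi^\Z}(-1)^{p-1}\dim(L_0/L_p)\,t(s).
\]

\emph{Step 3: collecting terms.}
Expand $t(s)$ over the chains \eqref{eq:basis1}. Put $\mu_i=\dim M_i/M_{i-1}$,
and let $c_1,\dots,c_j$ be the dimensions of the nonzero steps from $M_l$ up to
$L_0$. For given $\mu$ and $c$, each chain in $\Fl_{(\mu,c)}$ occurs twice. It
occurs with $L_p=M_l$, where $p=j$ and $\dim L_0/L_p=|c|$. It also occurs with
$L_p\neq M_l$, where $p=j-1$ and $\dim L_0/L_p=|c|-c_1$. Its total coefficient
is $(-1)^{j-1}c_1$.
\end{proof}

\subsection{The base change fundamental lemma for parahoric Hecke algebras}

\begin{proof}[Proof of Theorem \ref{main}]
We prove \eqref{eq:FL} by induction on $n\geq1$, assuming it in all smaller
positive ranks. If $P$ is reducible, it follows from Lemma \ref{lem:descent},
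applied over $E$ to $z$ and over $F$ to $bz=\sum_ibz_i'\otimes bz_i''$.

Let $P$ be irreducible. We may assume that $z$ is homogeneous of degree $d$, so
that $bz$ is homogeneous of degree $rd$. If $v(P(0))\neq rd$, both sides of
\eqref{eq:FL} vanish for reasons of support. Otherwise Lemma \ref{lem:norm}(2)
gives $\delta$ with $P_\delta=P$, and $v(\det\delta)=d$. Let $\gamma$ be a norm
of $\delta$. Then \S\ref{ssec:setup} applies to $(\delta,z)$ over $E$ and to
$(\gamma,bz)$ over $F$, giving numbers $I_E(\nu)$ and $I_F(\nu)$. By
\eqref{eq:I}, we must show that $D(\nu):=I_E(\nu)-I_F(\nu)$ vanishes.

Let $\lambda$ be a composition of some $m<n$. Since $q_E=q_F^r$, formula
\eqref{eq:flat} gives
\[
b(z^\flat)=(bz)^\flat ,
\]
where $\flat$ is taken over $E$ on the left and over $F$ on the right. Hence the
integral in Proposition \ref{prop:A} has the same value over $E$ and over $F$.
For $m=0$ this is the displayed equality itself. For $m>0$ it follows from the
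induction hypothesis for $z^\flat$ and from Lemma \ref{lem:weyl} with
$\kappa=R(P,\cdot)^{-1}$. Proposition \ref{prop:B} now gives
\[
\sum_{\mu\leq\lambda}D'(\mu)=0,\qquad\text{where}\quad
D'(\mu):=\sum_c(-1)^{j-1}c_1\,D(\mu,c).
\]
By induction on $|\lambda|$, we get $D'(\lambda)=0$ whenever $|\lambda|<n$.

Suppose that $D\neq0$. Zero parts do not affect $D$, so we can choose
$\nu=(\nu_1,\dots,\nu_l)$ with positive parts, $D(\nu)\neq0$, and $l$ as large as
possible. Then only $c=(\nu_l)$ contributes to $D'(\nu_1,\dots,\nu_{l-1})$, and
\[
0=D'(\nu_1,\dots,\nu_{l-1})=\nu_lD(\nu).
\]
This is a contradiction.
\end{proof}

\begin{thebibliography}{BDK86}

\bibitem[AC89]{AC89} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change,
and the advanced theory of the trace formula}, Ann. of Math. Studies 120,
Princeton Univ. Press, 1989.

\bibitem[BI26]{BI26} S.~Bartling and K.~Ito, \emph{Close fields, affine Springer
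fibers and fundamental lemmas}, arXiv:2603.18574.

\bibitem[Ber84]{Ber84} J.~Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e
par P.~Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local,
Hermann, 1984, 1--32.

\bibitem[BDK86]{BDK86} J.~Bernstein, P.~Deligne and D.~Kazhdan, \emph{Trace
Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986),
180--192.

\bibitem[BP21]{BP21} R.~Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis
fundamental lemma}, Duke Math. J. 170 (2021); arXiv:1901.02653.

\bibitem[Bor76]{Bor76} A.~Borel, \emph{Admissible representations of a semi-simple
group over a local field with vectors fixed under an Iwahori subgroup}, Invent.
Math. 35 (1976), 233--259.

\bibitem[Clo90]{Clo90} L.~Clozel, \emph{The fundamental lemma for stable base
change}, Duke Math. J. 61 (1990), 255--302.

\bibitem[Fen20]{Fen20} T.~Feng, \emph{Nearby cycles of parahoric shtukas, and a
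fundamental lemma for base change}, Selecta Math. 26 (2020); arXiv:1711.02243.

\bibitem[Hai09]{Hai09} T.~Haines, \emph{The base change fundamental lemma for
central elements in parahoric Hecke algebras}, Duke Math. J. 149 (2009),
569--643; corrigendum, arXiv:0910.4656.

\bibitem[HL11]{HL11} G.~Henniart and B.~Lemaire, \emph{Changement de base et
induction automorphe pour $\GL_n$ en caract\'eristique non nulle}, M\'em. Soc.
Math. Fr. 124 (2011).

\bibitem[Jia26]{Jia26} W.~Jiang, \emph{Base change fundamental lemma for central
elements in depth-zero Hecke algebras over local function fields},
arXiv:2607.10073.

\bibitem[Kot80]{Kot80} R.~Kottwitz, \emph{Orbital integrals on $\GL_3$}, Amer. J.
Math. 102 (1980), 327--384.

\bibitem[Kot86]{Kot86} R.~Kottwitz, \emph{Base change for unit elements of Hecke
algebras}, Compositio Math. 60 (1986), 237--250.

\bibitem[Kot88]{Kot88} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127
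(1988), 629--646.

\bibitem[Lab90]{Lab90} J.-P.~Labesse, \emph{Fonctions \'el\'ementaires et lemme
fondamental pour le changement de base stable}, Duke Math. J. 61 (1990), 519--530.

\bibitem[Lan80]{Lan80} R.~Langlands, \emph{Base change for $\GL(2)$}, Ann. of
Math. Studies 96, Princeton Univ. Press, 1980.

\bibitem[Lau04]{Lau04} E.~Lau, \emph{On generalised $\mathcal{D}$-shtukas}, thesis,
Universit\"at Bonn, 2004.

\bibitem[MS10]{MS10} R.~Meyer and M.~Solleveld, \emph{Resolutions for
representations of reductive $p$-adic groups via their buildings}, J. Reine Angew.
Math. 647 (2010), 115--150.

\bibitem[Min08]{Min08} A.~M\'{\i}nguez, \emph{Correspondance de Howe explicite:
paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 717--741.

\bibitem[MT23]{MT23} G.~Moss and J.~Trias, \emph{Towards a theta correspondence in
families for type II dual pairs}, arXiv:2312.12031.

\bibitem[Ngo06]{Ngo06} B.~C.~Ng\^o, \emph{$\mathcal{D}$-chtoucas de Drinfeld \`a
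modifications sym\'etriques et identit\'e de changement de base}, Ann. Sci. \'Ec.
Norm. Sup\'er. 39 (2006), 197--243.

\bibitem[RD10]{RD10} W.~Ray-Dulany, \emph{Base change for the Iwahori--Hecke
algebra of $\GL_2$}, thesis, University of Maryland, 2010.

\bibitem[SS97]{SS97} P.~Schneider and U.~Stuhler, \emph{Representation theory and
sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997), 97--191.

\bibitem[SVP26]{SVP26} J.~Shen and R.~Van Peski, \emph{Eigenvalues of $p$-adic
random matrices}, arXiv:2601.06283.

\end{thebibliography}

\end{document}
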